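\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lm}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Mixed dynamics on whole intervals of parameters]{Reversible mixed dynamics on whole intervals of parameters near homoclinic tangencies of analytic maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study real-analytic families of $2$-dimensional reversible maps that unfold a quadratic, or a symmetric cubic, homoclinic tangency of a symmetric saddle. We prove that every such family enters an open set of reversible maps all of which are infinitely renormalizable, with renormalizations accumulating on every Chirikov standard map. In this open set, the maps that fail to have infinitely many sinks, sources and elliptic orbits have infinite codimension. Hence, in a typical analytic family, reversible mixed dynamics occurs for \emph{every} parameter in an open and dense subset of each Newhouse interval.
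\end{abstract}

\maketitle

\section{Introduction}

Newhouse \cite{N74,N79} showed that the unfolding of a homoclinic tangency of a dissipative surface diffeomorphism produces intervals in which a residual set of parameters gives infinitely many sinks. When some saddles contract area and others expand it, sinks and sources appear together and their closures meet \cite{GST97}. This is known as mixed dynamics; see \cite{GT17}.

Its natural setting is the class of \emph{reversible} maps, those satisfying $f^{-1}=RfR$ for an involution $R$. Such a map has \emph{reversible mixed dynamics} if it has infinitely many sinks, sources, symmetric elliptic orbits, and saddles with Jacobian less than, equal to and greater than one, and the closures of these families have a common point. The following problem was posed in \cite{DGGLS13}.

\medskip
\noindent{\bf RMD Conjecture.} \emph{Reversible mixed dynamics is generic in the Newhouse regions that adjoin reversible maps with symmetric homoclinic or heteroclinic tangencies.}
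\medskip

Gonchenko, Lamb, Rios and Turaev \cite{GLRT14} proved it in the space of smooth reversible maps, and outlined an argument for the analytic topology. For one-parameter families it is known for two kinds of heteroclinic cycles \cite{LS04,DGGLS13}. Delshams, M.~Gonchenko, S.~Gonchenko and L\'azaro \cite{DGGL} proved it for a symmetric couple of quadratic homoclinic tangencies whose global maps are not conservative. A single symmetric tangency, quadratic or cubic, is listed as the remaining case in \cite{DGGL,GGS}.

All these results produce residual sets by nesting very small intervals. They say nothing about the other question recalled in \cite{DGGL}: how often does one meet infinitely many attractors? For dissipative maps, the parameters with infinitely many sinks of bounded combinatorial complexity form a null set \cite{TY86,GK07}, and Palis \cite{P00} conjectured that typical systems have finitely many attractors. Berger \cite{B16,B17} found open sets of families in which a generic family has infinitely many sinks for all parameters. His families have finite smoothness, and the maps either are non-invertible or act in dimension at least three; see also \cite{BCP}. For surface diffeomorphisms there are codimension-two laminations of maps with infinitely many sinks \cite{BMP}, and a dense set of smooth families that have infinitely many sinks for an open set of parameters \cite{MT26}. We know of no published result that gives a set of positive measure in typical analytic families.

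This paper answers the question for reversible maps. We treat the three homoclinic configurations at once and prove the following.
\begin{itemize}
\item Every generic analytic unfolding crosses an \emph{open} set of reversible maps, each of which contains arbitrarily accurate copies of all standard maps.
\item Each of these maps has infinitely many asymmetric periodic orbits with non-real multipliers. Such an orbit is a sink or a source unless its Jacobian is exactly one.
\item Consequently, in a typical analytic family, reversible mixed dynamics occurs for all parameters in an open set, which is dense in every Newhouse interval.
\end{itemize}
Here ``typical'' holds both in the sense of Baire and in the sense of prevalence \cite{HSY}.

The mechanism comes from Chirikov's description of a stochastic layer \cite{Ch79}. Near the split loop of a weak saddle, the return map is the separatrix map; see \cite{PT07,ST08} for rigorous treatments and for its elliptic orbits. Near each of its resonances the separatrix map resembles a standard map. If the saddle has multipliers $e^{\pm\lambda}$, the parameters of these standard maps form a geometric progression of ratio $e^{\lambda}$. So for small $\lambda$ every value is almost attained, \emph{without any tuning}. A standard map with a small parameter has a weak saddle again, and one may try to continue forever.

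The obstacle is that the next splitting is exponentially small, while the copy differs from a true standard map by terms of order $\lambda$. We overcome it by a counting argument. The splitting of the exact separatrix map is holomorphic in two parameters and obeys an almost sharp upper bound. At one reference point, Gelfreich's theorem \cite{G99} shows that this bound is attained. Interpolation then shows that the splitting is too small for only a small fraction of the available resonances, and we follow the others.

Weak saddles of the H\'enon map were used by Duarte \cite{D99,D08} to construct conservative Newhouse regions. Our upper bounds follow the method of Fontich and Sim\'o \cite{FS90}. Universality for a residual set of analytic conservative maps is due to Gelfreich and Turaev \cite{GeT10}. The universality obtained here concerns a smaller class of limit maps, but it holds on an open set.

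Section~\ref{s:main} gives the hypotheses and Theorems~\ref{t1}--\ref{t4}. Section~\ref{s:prelim} constructs the local and global maps near a weak loop. Theorem~\ref{t1} is proved in Section~\ref{s:t1}, Theorem~\ref{t2} in Section~\ref{s:t2}, and Theorems~\ref{t3} and~\ref{t4} in Section~\ref{s:t34}. Section~\ref{s:ex} contains examples.

\section{Setting and main results}\label{s:main}

\subsection{The framework}

Let $M^2$ be a real-analytic surface, orientable or not, and $R$ an analytic involution. Fix a complex neighbourhood $Q$ of $M^2$. Let $\mathcal R_Q$ be the space of $R$-reversible analytic diffeomorphisms that extend holomorphically to $Q$, with uniform convergence on compact subsets of $Q$. Families are analytic in the point and the parameter jointly, and continuous in $\mathcal R_Q$.

If $f$ is reversible, each map $Rf^j$ is an involution reversing $f$; we call these maps the \emph{reversors} of $f$. A periodic orbit is \emph{symmetric} if it is $R$-invariant. The other periodic orbits come in \emph{couples} exchanged by $R$, with inverse multipliers. The \emph{Jacobian} $J$ of an orbit is the product of its multipliers. An orbit is \emph{nondegenerate} if $1$ is not a multiplier.

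We consider one-parameter families $\{f_\mu\}$ satisfying two hypotheses.
\begin{itemize}
\item[\textsf{[A]}] The map $f_0$ has a symmetric saddle periodic orbit.
\item[\textsf{[B]}] This orbit has a homoclinic tangency that unfolds generically. Precisely, let $t$ be a coordinate on the unstable manifold near the homoclinic point, and let $U(t,\mu)$ be the restriction to it of a local defining function of the stable manifold. Then at $(t,\mu)=(0,0)$ one of the following holds:
\begin{itemize}
\item (quadratic case) $U=U_t=0$ and $U_{tt}U_\mu\neq0$;
\item (cubic case) $U(0,\mu)\equiv0$, $U_t=U_{tt}=0$ and $U_{ttt}U_{t\mu}\ne0$.
\end{itemize}
\end{itemize}
The quadratic case covers both a symmetric tangency and a symmetric couple of tangencies. The cubic case is the generic unfolding of a symmetric cubic tangency, in which the symmetric homoclinic orbit persists. A \emph{Newhouse interval} is an open interval containing a dense set of parameters at which \textsf{[A,B]} hold.

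A \emph{renormalization} of a reversible map $F$ is a first return map to a domain, or a restriction of such a map, written in analytic coordinates in which a reversor of $F$ acts linearly. The domain is either a disc or a strip whose two sides are identified by $F$; in the second case it is an annulus. A renormalization of a renormalization is also called a renormalization. Distinct periodic orbits of a renormalization give distinct periodic orbits of $F$. They have the same multipliers, and symmetric orbits correspond to symmetric ones.

On the cylinder $\mathbb R/2\pi\mathbb Z\times\mathbb R$, put
\begin{equation}\label{model}
\begin{gathered}
V_h(x,y)=\Bigl(x,\;y+\frac h2\sin x\Bigr),\qquad
P_{h,\nu}(x,y)=\Bigl(x+\frac{2\pi}{\nu}\log\Bigl(1+\frac{\nu hy}{2\pi}\Bigr),\;y\Bigr),\\
S_{h,\nu}=V_hP_{h,\nu}V_h,
\end{gathered}
\end{equation}
where $P_{h,0}(x,y)=(x+hy,y)$. These maps are reversed by $(x,y)\mapsto(-x,y)$. The map $S_{h,\nu}$ is a separatrix map. The map $S_h:=S_{h,0}$ is the standard map with parameter $K=h^2$: along its orbits,
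\begin{equation}\label{std}
x_{n+1}-2x_n+x_{n-1}=K\sin x_n .
\end{equation}

\begin{defn}
A reversible map $f$ is \emph{standard-universal} if there is a point $z_\infty\in M^2$ with the following property. For every $h>0$, there is a sequence of renormalizations of $f$, reversed by $(x,y)\mapsto(-x,y)$, that converges to $S_h$ in $C^1$ on compact subsets of the cylinder. Their domains in $M^2$ shrink to $z_\infty$, and their return times tend to infinity.
\end{defn}

We denote by $\mathcal U_Q$ the \emph{interior} of the set of standard-universal maps in $\mathcal R_Q$.

\subsection{The results}

\begin{theorem}\label{t1}
Let $\{f_\mu\}$ satisfy {\rm\textsf{[A,B]}}. Then every segment $[-\mu_0,\mu_0]$, $\mu_0>0$, contains an open interval $\delta$ such that $f_\mu\in\mathcal U_Q$ for all $\mu\in\delta$.
\end{theorem}

\begin{theorem}\label{t2}
A standard-universal map has infinitely many periodic orbits of each of the following kinds, and each kind accumulates at $z_\infty$: symmetric elliptic orbits, symmetric saddles, asymmetric saddles, and asymmetric orbits with non-real multipliers. The map has reversible mixed dynamics unless infinitely many of its nondegenerate asymmetric periodic orbits have $J=1$.
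\end{theorem}

To say what a typical family is, let $M^2$ be closed and analytically embedded in $\mathbb R^d$. Let $\mathrm{pr}$ be an analytic retraction of a tubular neighbourhood onto $M^2$. Let $\mathcal B$ be the completion of the space of polynomial maps $\mathbb R^d\to\mathbb R^d$ in the supremum norm over a complex ball containing $M^2$. For $Y$ in a small ball $\mathcal B_0\subset\mathcal B$, set
\[
A_Y=\mathrm{pr}\circ(\id+Y)|_{M^2},\qquad f^Y=A_Y\,f\,R\,A_Y^{-1}R .
\]
This is the usual way of perturbing a reversible map \cite{RQ92}: $f^Y$ is analytic and $R$-reversible. A property holds for \emph{typical} $Y$ if the exceptional set is both meagre and shy (Haar null, see \cite{HSY}).

\begin{theorem}\label{t3}
Let $M^2$ be closed.
\begin{itemize}
\item[(a)] Let $f$ be an analytic reversible map. For every $m$, the set of $Y$ for which $f^Y$ is standard-universal but has no reversible mixed dynamics lies in a countable union of submanifolds of codimension $m$.
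\item[(b)] Let $\{f_\mu\}$ be an analytic family with any finite number of parameters. For typical $Y$, every standard-universal member of the family $\{f_\mu^Y\}$ has reversible mixed dynamics.
\end{itemize}
\end{theorem}

Together these results give the following strong form of the RMD Conjecture for homoclinic tangencies.

\begin{theorem}\label{t4}
Let $M^2$ be closed and let $\{f_\mu\}$ be an analytic one-parameter family of reversible maps.
\begin{itemize}
\item[(a)] If {\rm\textsf{[A,B]}} hold, every segment $[-\mu_0,\mu_0]$ contains an interval $\delta$ such that, for typical $Y$ in a neighbourhood of $0$, the map $f_\mu^Y$ has reversible mixed dynamics for every $\mu\in\delta$.
\item[(b)] For typical $Y$, every Newhouse interval of $\{f^Y_\mu\}$ contains an open and dense set of parameters at all of which $f_\mu^Y$ has reversible mixed dynamics.
\end{itemize}
\end{theorem}

\begin{remark}
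Some non-conservativity assumption is necessary, since Theorem~\ref{t1} also applies to area-preserving families. For a given family, it suffices that no local branch of nondegenerate asymmetric periodic orbits has $J\equiv1$. There are countably many branches, and $J$ is analytic along each. Theorem~\ref{t2} then gives reversible mixed dynamics for all but countably many $\mu\in\delta$, with no perturbation. We do not verify this condition for any explicit family. Nor do we claim that the open set in Theorem~\ref{t4}(b) has full measure.
\end{remark}

\section{Preliminary geometric and analytic constructions}\label{s:prelim}

\subsection{The local map}

The normal form of a reversible analytic saddle converges \cite{MW83}. We need bounds that remain uniform as the multipliers tend to $1$.

\begin{lm}\label{l:nf}
Given $C_0,r_0>0$, there is $r>0$ with the following property. Let $0<|\lambda|\le C_0$ and $\Re\lambda\ge|\lambda|/2$. Let
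\[
F(u,v)=(e^\lambda u,e^{-\lambda}v)+\varphi(u,v)
\]
be holomorphic for $|u|,|v|<r_0$ and reversed by $\iota(u,v)=(v,u)$. Assume that $\varphi$ vanishes to second order at $0$ and that $|\varphi|\le C_0|\lambda|$.

Then there are a holomorphic map $N$ on $|u|,|v|<r$, tangent to the identity at $0$ and commuting with $\iota$, and a holomorphic function $\ell$ on $|w|<r^2$ with $\ell(0)=0$, such that $\|DN-I\|\le\frac12$, $|\ell|\le\frac18$ and
\begin{equation}\label{nf}
F\circ N(u,v)=N(e^{\lambda_w}u,\,e^{-\lambda_w}v),\qquad w=uv,\quad\lambda_w=\lambda(1+\ell(w)),
\end{equation}
whenever both arguments of $N$ lie in the bidisc. Both $N$ and $\ell$ depend holomorphically on parameters, and they are real if $F$ is real.
\end{lm}

\begin{proof}
Give the monomial $u^iv^j$ the weight $i-j$. The resonant terms have weight $1$ in the first component and weight $-1$ in the second. By the Poincar\'e--Dulac theorem, there is a unique formal $N$ such that $N-\id$ has no resonant terms and $\widehat F=N^{-1}FN$ has the form $(A(w)u,B(w)v)$.

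Both $N$ and $\iota N\iota$ normalize $F^{-1}$ in this sense. Hence they coincide, and $\iota\widehat F\iota=\widehat F^{-1}$. It follows that the formal map $w\mapsto wA(w)B(w)$ is an involution tangent to the identity, so it is the identity. Thus $AB=1$, and \eqref{nf} holds formally.

Write the first component of $N$ as $u+n$; the second is obtained by symmetry. Denote the part of weight $k$ of a series by $[\cdot]_k$. Then \eqref{nf} reads
\begin{equation}\label{rec}
(e^{\lambda_w}-e^\lambda)u=[\varphi_1\circ N]_1,\qquad
(e^{k\lambda_w}-e^\lambda)[n]_k=[\varphi_1\circ N]_k\quad(k\neq1).
\end{equation}
These equations determine the terms of each degree in $u\ell$ and $n$ from terms of lower degree.

Use the algebra norm $\|\sum c_{ij}u^iv^j\|=\sum|c_{ij}|r^{i+j}$, and suppose that $\|n\|\le r$ and $\|\ell\|\le\frac18$. Then $\|\varphi_1\circ N\|\le C|\lambda|r^2$. For $k\ne1$ put $\zeta=k\lambda_w-\lambda=\lambda(k-1)+\lambda k\ell$. Since $|k|\le2|k-1|$, one of $\|e^{\zeta}\|$ and $\|e^{-\zeta}\|$ is at most $e^{-|\lambda|/4}$. A geometric series gives
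\[
\|(e^{k\lambda_w}-e^\lambda)^{-1}\|\le C/|\lambda| .
\]
So the new $n$ and $\ell$ computed from \eqref{rec} satisfy $\|n\|\le Cr^2$ and $\|\ell\|\le Cr$.

For small $r$, the iteration of \eqref{rec} from $n=\ell=0$ therefore preserves our bounds. It converges coefficientwise to the formal solution, which obeys the same bounds. Cauchy's estimate gives the bound on $DN$ after halving $r$. Each coefficient depends holomorphically on parameters, and hence so do the sums.
\end{proof}

\subsection{Construction of the global map near a weak loop}\label{s:loop}

We use two reversible vector fields $X$, the pendulum and the ``fish''. Each has a linear reversor $\rho$, a saddle at $0$ and a homoclinic solution $\gamma=(\gamma_1,\gamma_1')$:
\[
\begin{array}{lllll}
\textsf{(P)}& X=(y,\sin x),&\rho=(-x,y),&\gamma_1=4\arctan e^s,& s_*=\pi/2,\\[2pt]
\textsf{(F)}& X=(y,x-x^2),&\rho=(x,-y),&\gamma_1=\frac32\cosh^{-2}(s/2),& s_*=\pi .
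\end{array}
\]
In case \textsf{(P)}, $x$ is taken modulo $2\pi$. In both cases $\rho\gamma(s)=\gamma(-s)$, and $\gamma(s)\sim ce^s(1,1)$ as $\Re s\to-\infty$ for some $c>0$. The solution is holomorphic for $\Re s<0$ and for $|\Im s|<s_*$. Put $D_L=\{|\Im x|<L,\ |y|<L\}$ in case \textsf{(P)} and $D_L=\{|x|<L,\ |y|<L\}$ in case \textsf{(F)}.

Fix $0<\sigma<s_*$ and $0<\eta<\min\{\frac14,\frac1{10}(s_*-\sigma)\}$. Let $\Sigma(\eta)$ be the $\eta$-neighbourhood of the segment $[-i\sigma,i\sigma]$. The solution $\gamma$ is holomorphic and bounded on the convex set
\[
W=\{s-\zeta:\ s\in\Sigma(4\eta),\ |\arg\zeta|\le\pi/4\}.
\]
Choose $L=L(\sigma)$ so that $\gamma(W)\subset D_{L-4}$.

Let $h\in\mathbb C$ be small, with $|\arg h|\le\pi/6$. We call $F$ \emph{$h$-admissible} if it is holomorphic on $D_L$, is reversed by $\rho$, and satisfies
\[
\sup_{D_L}|F-\id-hX|<C_0|h|^2 .
\]
Constants below may depend on $\sigma$ and $C_0$, but not on $F$ or $h$. The symbol $o(1)$ refers to $h\to0$ and is uniform in $F$. We write
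\[
E=\exp\bigl(-2\pi\sigma\Re(1/h)\bigr),\qquad \rho_0(t,w)=(-t,w).
\]

\begin{lm}\label{l:glue}
For small $h$, an $h$-admissible map $F$ has a symmetric saddle near $0$ with multipliers $e^{\pm\lambda}$, where $\lambda=\lambda(F)=h+\Oo(h^2)$. There are $w_0>0$, independent of $F$ and $h$, and holomorphic maps $\Phi^u$ and $\Phi^s=\rho\Phi^u\rho_0$, defined for $\lambda t\in\Sigma(3\eta)$ and $|w|<w_0$, with the following properties.
\begin{itemize}
\item[(a)] $F\Phi^{u,s}(t,w)=\Phi^{u,s}(t+1,w)$ and $\Phi^u(0,w)\in\Fix\rho$. The curves $\Phi^{u,s}(\cdot,0)$ are the unstable and stable separatrices. Moreover,
\[
|\Phi^{u,s}(t,w)-\gamma(\lambda t)|\le C|w|+o(1),
\]
and the Jacobians with respect to $(\lambda t,w)$ are bounded away from $0$ and $\infty$.
\item[(b)] The global map $G=(\Phi^s)^{-1}\Phi^u$ has the form $(t+\alpha,w+\beta)$, with $\alpha$ and $\beta$ $1$-periodic in $t$, and $\rho_0G$ is an involution. The \emph{splitting}
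\[
\eps=\eps(F):=\beta_t(0,0)/2\pi
\]
satisfies $|\eps|\le CE$. On each fixed strip $|\Im t|\le B$, for $|w|<w_0/2$,
\begin{equation}\label{ab}
\alpha=\Oo(E/|h|),\qquad\beta=\eps\sin2\pi t+\Oo(E^2/|h|+E|w|).
\end{equation}
\item[(c)] Let $F$ and $h>0$ be real. There is $b_0>0$, bounded away from $0$ and $\infty$, such that the following holds with $w_n=b_0e^{-\lambda n}$. If $w_n\le e^{-1/h}$, $|t|\le B$ and $|w/w_n-1|\le Bh$, then
\begin{equation}\label{pass}
F^n\Phi^s(t,w)=\Phi^u(t+T_n(w),w),\qquad T_n(w)=\lambda^{-1}\log(w/w_n)+\Oo(nw_n).
\end{equation}
\end{itemize}
The numbers $\lambda(F)$ and $\eps(F)$ do not depend on $\sigma$, and they depend holomorphically on parameters. Only the restriction of $F$ to $D_{L-2}$ is used.
\end{lm}

\begin{proof}
\emph{The saddle.} Since $(F-\id)/h=X+\Oo(h)$, there is a unique fixed point $O$ near $0$, and $O=\Oo(h)$. By uniqueness $\rho O=O$, so the multipliers are $e^{\pm\lambda}$ with $\lambda=h+\Oo(h^2)$. In particular $|\arg\lambda|\le\pi/4$. Let $\xi=(1,1+\Oo(h))$ be the expanding eigenvector. In the affine coordinates $O+u\xi+v\rho\xi$, Lemma~\ref{l:nf} applies with $r$ independent of $h$. We include this affine change in $N$.

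Any limit $p(u)$ of the bounded family $N(u,0)$ as $h\to0$ satisfies $up'(u)=X(p(u))$, $p(0)=0$ and $p'(0)=(1,1)$. These conditions determine $p$. Hence $N(ce^s,0)\to\gamma(s)$.

\emph{Continuation.} Fix $T$ with $ce^{-T}<r/4$, and let $m=\lceil(T+1)/\Re\lambda\rceil$. For $s\in\Sigma(4\eta)$ and small $|w|$, put
\[
\Phi(s,w)=F^mN(u,w/u),\qquad u=c\,e^{(1+\ell(w))(s-m\lambda)}.
\]
The point $N(u,w/u)$ lies within $C|w|+o(1)$ of $\gamma(s-m\lambda)$. The points $s-j\lambda$, $0\le j\le m$, belong to $W$. Along them $F\gamma(s')=\gamma(s'+\lambda)+\Oo(h^2)$, while $DF=I+\Oo(h)$ and $m=\Oo(1/|h|)$.

By the discrete Gronwall inequality, $\Phi$ is well defined for $|w|$ below a fixed constant, and $|\Phi(s,w)-\gamma(s)|\le C|w|+o(1)$. Its Jacobian is bounded away from $0$ and $\infty$, because $du\wedge dv=(1+\ell)\,ds\wedge dw$. By \eqref{nf}, $F\Phi(s,w)=\Phi(s+\lambda,w)$, and $\Phi$ does not depend on the choice of $m$.

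The curve $\gamma$ crosses $\Fix\rho$ transversally at $s=0$. So there is a holomorphic function $s_0(w)=\Oo(w)+o(1)$ with $\Phi(s_0(w),w)\in\Fix\rho$. Setting $\Phi^u(t,w)=\Phi(\lambda t+s_0(w),w)$ gives (a).

\emph{The global map.} By (a) and the inverse function theorem, $\Phi^s$ is injective on balls of a fixed radius in the variables $(\lambda t,w)$. Their images contain balls of a fixed radius. After decreasing $w_0$, we obtain a unique branch of $G$ near the identity for $\lambda t\in\Sigma(2\eta)$, with $|\lambda\alpha|,|\beta|\le1$.

By uniqueness, $G$ commutes with $t\mapsto t+1$, and $G(0,w)=(0,w)$. The map $\rho_0G=(\Phi^u)^{-1}\rho\,\Phi^u$ is an involution. The domain of $t$ is convex and contains a disc of radius $2$ around each point of $[-i\sigma,i\sigma]/\lambda$. Hence $\alpha$ and $\beta$ extend by periodicity to the strip $|\Im t|\le\sigma\Re(1/\lambda)$.

Since $1/\lambda=1/h+\Oo(1)$, their Fourier coefficients satisfy
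\[
|\lambda\alpha_k(w)|,\ |\beta_k(w)|\le(CE)^{|k|}\qquad(k\ne0).
\]
The mean values are controlled by $\alpha(0,w)=\beta(0,w)=0$. Thus $\alpha=\Oo(E/|h|)$ and $\beta=\Oo(E)$ on fixed strips, and $|\eps|\le CE$. By Cauchy's estimate, $\beta_t$ and $\beta_w$ are $\Oo(E)$ as well.

The involution property gives $\beta(-t-\alpha,w+\beta)=-\beta(t,w)$. So the even part of $\beta(t,0)$ is $\Oo(E^2/|h|)$. Its odd part is $i(\beta_1(0)-\beta_{-1}(0))\sin2\pi t+\Oo(E^2)$, which equals $\eps\sin 2\pi t+\Oo(E^2)$. This proves (b).

\emph{Passage near the saddle.} Put $b(w)=ce^{(1+\ell(w))s_0(w)}$. Then
\[
\begin{aligned}
\Phi^u(t,w)&=F^{m}N(u,w/u), & u&=b(w)e^{\lambda_w(t-m)},\\
F^m\Phi^s(t,w)&=N(w/v,v), & v&=b(w)e^{-\lambda_w(t+m)}.
\end{aligned}
\]
Apply \eqref{nf} $n-2m$ times to the second point. During this passage $|u|$ increases and $|v|$ decreases, and both end points lie in the bidisc. So the whole passage lies in the bidisc. We obtain \eqref{pass} with
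\begin{equation}\label{Tn}
T_n(w)=n+\lambda_w^{-1}\log\bigl(w/b(w)^2\bigr).
\end{equation}
Take $b_0=b(0)^2$. The estimate for $T_n$ follows from $\ell(w)=\Oo(w)$ and $b(w)=b(0)+\Oo(w)$.

Finally, $\lambda$ and $\eps$ are determined by the germ of the construction at $(0,0)$, and each step is holomorphic in parameters.
\end{proof}

The Lipschitz constant of the splitting is itself exponentially small.

\begin{lm}\label{l:lip}
If $F$ and $\widetilde F$ are $h$-admissible, then
\[
|\eps(F)-\eps(\widetilde F)|\le C|h|^{-2}E\,\sup_{D_L}|F-\widetilde F| .
\]
\end{lm}

\begin{proof}
Let $\Delta=\sup|F-\widetilde F|$; we may assume $0<\Delta\le2C_0|h|^2$. Define a vector field $Z$ on $D_{L-1}$ by
\[
Z\bigl(\tfrac12(z+Fz)\bigr)=Fz-z,\qquad\text{so that}\qquad F=(\id+Z/2)(\id-Z/2)^{-1}.
\]
Reversibility of $F$ is equivalent to the \emph{linear} condition $Z\circ\rho=-\rho Z$. Define $\widetilde Z$ in the same way. Then $Z=hX+\Oo(h^2)$ and $|Z-\widetilde Z|\le C\Delta$.

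For $|\zeta|\le4C_0|h|^2/\Delta$, the field $Z+\zeta(\widetilde Z-Z)$ defines a map $F_\zeta$ that is admissible on $D_{L-2}$, with a larger constant $C_0$. We have $F_0=F$ and $F_1=\widetilde F$. The function $\eps(F_\zeta)$ is holomorphic and bounded by $CE$, so the Schwarz lemma gives the claim.
\end{proof}

\subsection{The splitting for the standard map and the H\'enon map}

For $|\nu|\le1$ and small $h$, the map $S_{h,\nu}$ is $h$-admissible of type \textsf{(P)}. This holds for any $\sigma<\pi/2$, with a suitable $C_0$. Write the conservative H\'enon map
\begin{equation}\label{henon}
\xi_{n+1}-2\xi_n+\xi_{n-1}=h^2(\xi_n-\xi_n^2)
\end{equation}
in the coordinates $x=(\xi_n+\xi_{n-1})/2$, $y=(\xi_n-\xi_{n-1})/h$, and call it $H_h$. It is $h$-admissible of type \textsf{(F)}. For both $S_{h,\nu}$ and $H_h$ we have $2\cosh\lambda=2+h^2$.

The \emph{homoclinic invariant} $\omega$ is the area spanned by the derivatives of the two separatrices with respect to $s=\lambda t$ at the primary homoclinic point $t=0$. We use the following two theorems, stated in the usual unscaled coordinates.
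\begin{itemize}
\item For the standard map, $|\omega|=4\pi\lambda^{-2}e^{-\pi^2/\lambda}(\omega_0+o(1))$ as $h\to0^+$, where $\omega_0=1118.82\ldots\ne0$. This is Lazutkin's formula, proved by Gelfreich \cite{G99}; on the constant see also \cite{Su94}.
\item For the H\'enon map, $|\omega|=2\pi\lambda^{-2}e^{-2\pi^2/\lambda}(a_0+o(1))$ as $h\to0^+$, where $a_0\ne0$. The formula is due to Gelfreich \cite{G00}, with a complete proof in \cite{GB08}. Gelfreich and Sauzin \cite{GS01} proved that $a_0\neq0$.
\end{itemize}
Differentiating $\Phi^u=\Phi^sG$ at $(0,0)$ and using Lemma~\ref{l:glue}(a) shows that, in our coordinates, $|\eps|$ is comparable to $\lambda|\omega|$. Rescaling the coordinates changes $\omega$ by a constant times a power of $h$. Therefore
\begin{equation}\label{gelf}
h\log|\eps(S_h)|\to-\pi^2,\qquad h\log|\eps(H_h)|\to-2\pi^2\qquad(h\to0^+).
\end{equation}
This is all that we need from these theorems.

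\section{Proof of Theorem~\ref{t1}}\label{s:t1}

\subsection{The return maps near the loop}

\begin{lm}\label{l:ren}
Fix $\kappa<4\pi\sigma$ and $h_{\max},L'>0$, and let $h>0$ be small. Let $F$ be real and $h$-admissible, of either type, with $|\eps|\ge e^{-\kappa/h}$. Put
\[
h_n=\Bigl(\frac{2\pi|\eps|}{\lambda w_n}\Bigr)^{1/2},\qquad\text{so that}\qquad h_{n+1}=e^{\lambda/2}h_n .
\]
For every $n$ with $h/10\le h_n\le h_{\max}$, the map $F$ has a renormalization $F_n$ on the annulus $|y|<L'$, reversed by $(x,y)\mapsto(-x,y)$. It extends holomorphically to $\{|\Im x|<L',\ |y|<L'\}$, where
\begin{equation}\label{close}
|F_n-S_{h_n,\lambda}|\le Ch^{-5}E^2/|\eps| .
\end{equation}
On the rectangle $|x|\le2\pi$, $|y|<L'$, the coordinate map of this renormalization has derivative $\Oo(h)$ and takes values within $o(1)$ of $\gamma(0)$.
\end{lm}

\begin{proof}
We have $w_n=\Oo(Eh^{-3})$ and $n=\Oo(h^{-2})$. Consider the real strip $\Phi^u\{|t|\le\frac12,\ |w|<w_0\}$, whose sides are identified by $F$.

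An orbit starting in the strip with $w$ near $w_n$ follows $\gamma$ to the neighbourhood of the saddle, crosses that neighbourhood, and follows $\gamma$ back. It is near $\gamma(0)$ only at the beginning and at the end of this turn. There $\Phi^u$ is a chart in which $F$ is the unit translation, so the orbit meets the strip once per turn.

By Lemma~\ref{l:glue}, the first return map is therefore $PG$, where $P(t,w)=(t+T_n(w),w)$ and $t$ is taken modulo $1$. The reversor $\rho$ acts as $\rho_0G$.

Put $x=2\pi t$ if $\eps>0$ and $x=2\pi t+\pi$ if $\eps<0$. Put also
\[
w=w_n\Bigl(1+\frac{\lambda h_n}{2\pi}y\Bigr)=w_n+\frac{|\eps|}{h_n}\,y .
\]
In these coordinates $\rho_0$ is $(x,y)\mapsto(-x,y)$. Let $\Delta=h^{-5}E^2/|\eps|$, which is exponentially small. Since $E\le CE^2/|\eps|$, formulas \eqref{ab} and \eqref{pass} give
\[
G=V_{h_n}^2+\Oo(\Delta),\qquad P=P_{h_n,\lambda}+\Oo(\Delta)
\]
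on any fixed domain $\{|\Im x|\le B,\ |y|\le B\}$.

It remains to make the reversor linear. The map $A=\frac12(\id+G)=V_{h_n}+\Oo(\Delta)$ is a change of coordinates, and $A\rho_0G=\rho_0A$. Hence
\[
F_n:=A\,PG\,A^{-1}=A\,P\,\rho_0A^{-1}\rho_0=V_{h_n}P_{h_n,\lambda}V_{h_n}+\Oo(\Delta)
\]
is reversed by $\rho_0$. The last assertion follows from Lemma~\ref{l:glue}(a).
\end{proof}

\subsection{A lower bound for the next splitting}

To repeat the construction we must bound $|\eps(S_{h_n,\lambda})|$ from below. We cannot do this for all $n$, but we can for most of them.

\begin{lm}\label{l:int}
For every $\theta>0$ there is $\theta'>0$ such that the following holds for all small $a>0$. Let $\phi$ be holomorphic on $|z|\le4$, with $|\phi|\le e^{\theta'/a}$ and $|\phi(0)|\ge e^{-\theta'/a}$. Then any $a$-separated subset of $[-1,1]$ contains at most $1/(100a)$ points at which $|\phi|\le e^{-\theta/a}$.
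\end{lm}

\begin{proof}
Choose $0<\tau\le1/200$ with $\tau\log(2e/\tau)<\theta/4$. Put $\theta'=\frac14\min(\tau,\theta)$ and $m=\lceil\tau/a\rceil$. If the claim fails, there are such points $z_0<\dots<z_m$. Hermite's interpolation formula gives
\[
\phi(0)=\sum_{j=0}^m\phi(z_j)\prod_{i\ne j}\frac{z_i}{z_i-z_j}
+\frac1{2\pi i}\oint_{|\zeta|=4}\frac{\phi(\zeta)}{\zeta}\prod_{j=0}^m\frac{z_j}{z_j-\zeta}\,d\zeta .
\]
The integral term is at most $e^{\theta'/a}3^{-m}\le e^{-3\tau/(4a)}$. Since $|z_i-z_j|\ge a|i-j|$, the sum is at most
\[
e^{-\theta/a}\sum_j\frac{a^{-m}}{j!\,(m-j)!}\le e^{-\theta/a}\Bigl(\frac{2e}{am}\Bigr)^m\le e^{-\theta/(2a)} .
\]
For small $a$ this contradicts $|\phi(0)|\ge e^{-\theta'/a}$.
\end{proof}

Define the holomorphic function
\[
\vartheta(h,\nu)=e^{\pi^2/h}\,\eps(S_{h,\nu}).
\]
Apply Lemma~\ref{l:glue}(b) with $\sigma$ close to $\pi/2$, and use \eqref{gelf}. For every $\theta>0$ and all sufficiently small $a>0$, this gives
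\begin{equation}\label{updown}
|\vartheta(h,\nu)|\le e^{\theta/a}\quad\text{for }|h-a|\le a/5,\ |\nu|\le1,\qquad\text{and}\qquad|\vartheta(a,0)|\ge e^{-\theta/a}.
\end{equation}
Let $\theta_1$ be the number $\theta'$ that Lemma~\ref{l:int} assigns to $\theta=\frac12$. We call $\nu\in[0,3a]$ \emph{$a$-good} if $|\vartheta(a,\nu)|>e^{-\theta_1/a}$. Put $I_a=[\frac{19}{20}a,\frac{21}{20}a]$.

\begin{lm}\label{l:good}
The following holds for all small $a$.
\begin{itemize}
\item[(i)] Any $3a^2$-separated subset of $[0,3a]$ contains at most $1/(100a)$ numbers that are not $a$-good.
\item[(ii)] If $\nu$ is $a$-good, any $a^2/20$-separated subset of $I_a$ contains at most $1/(100a)$ numbers $h$ with $|\eps(S_{h,\nu})|\le e^{-10.5/h}$.
\end{itemize}
\end{lm}

\begin{proof}
For (i), apply Lemma~\ref{l:int} with $\theta=\theta_1$ to $\phi(z)=\vartheta(a,3az)$. Its hypotheses follow from \eqref{updown}.

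For (ii), apply it with $\theta=\frac12$ to $\phi(z)=\vartheta(a+az/20,\nu)$. The upper bound comes from \eqref{updown}, and the lower bound at $0$ is the goodness of $\nu$. Finally, $\pi^2/h+1/(2a)<10.5/h$ on $I_a$.
\end{proof}

\subsection{An open class that reproduces itself}

From now on we fix
\[
(\sigma,\kappa)=(3/2,\,11)\ \text{ in case \textsf{(P)}},\qquad(\sigma,\kappa)=(3,\,21)\ \text{ in case \textsf{(F)}} .
\]
In both cases $4\pi\sigma-\kappa>7.8$. We fix $C_0$ so that $S_{h,\nu}$ and $H_h$ are admissible even with the constant $C_0-1$.

\begin{defn}
A real map $F$ is an \emph{$a$-seed} if it is $h$-admissible for some $h\in I_a$, satisfies $|\eps(F)|>e^{-\kappa/h}$, and $\lambda(F)$ is $(a/2)$-good.
\end{defn}

By Lemma~\ref{l:lip} and the continuity of $\lambda(F)$, being an $a$-seed is an open condition among the real $\rho$-reversible holomorphic maps on $D_L$.

\begin{prop}\label{p:seed}
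There is $a_1>0$ such that the following holds for $0<a<a_1$.
\begin{itemize}
\item[(i)] There are values $h\in I_a$ for which $H_h$ and $S_h$ are $a$-seeds.
\item[(ii)] Every $a$-seed has a renormalization that is an $(a/2)$-seed of type {\rm\textsf{(P)}}.
\item[(iii)] Every reversible diffeomorphism that has an $a$-seed as a renormalization is standard-universal.
\end{itemize}
\end{prop}

\begin{proof}
(i) The condition on $\eps$ follows from \eqref{gelf}, since $\pi^2<11$ and $2\pi^2<21$. Take a grid of step $a^2$ in $I_a$ with at least $1/(10a)$ points. The corresponding numbers $\lambda=2\operatorname{arsinh}(h/2)$ lie in $[0,3a/2]$ and are $\frac34a^2$-separated. By Lemma~\ref{l:good}(i), at most $1/(50a)$ of them fail to be $(a/2)$-good.

(ii) Let $F$ be an $a$-seed, so that $0.94a\le\lambda\le1.06a$. Consider the indices $n$ with $h_n\in I_{a/2}$. Their number is at least
\[
\frac{2\log(21/19)}{\lambda}-1\ge\frac{0.18}{a},
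\]
and the values $h_n$ are $0.22a^2$-separated.

Apply Lemma~\ref{l:ren}, taking for $L'$ the value of $L$ in case \textsf{(P)}. Since $h\le2.3h_n$, we get
\begin{equation}\label{err}
|F_n-S_{h_n,\lambda}|\le e^{-7/h}\le e^{-3/h_n}.
\end{equation}
In particular, $F_n$ is $h_n$-admissible. The trace at its saddle is $2+h_n^2$ up to an exponentially small error, so $\lambda(F_n)=h_n+\Oo(a^3)$. Thus the numbers $\lambda(F_n)$ lie in $[0,3a/4]$ and are $\frac3{16}a^2$-separated.

By Lemma~\ref{l:good}(i) at the scale $a/4$, at most $0.04/a$ of these numbers fail to be $(a/4)$-good. Since $\lambda$ is $(a/2)$-good, Lemma~\ref{l:good}(ii) shows that $|\eps(S_{h_n,\lambda})|\le e^{-10.5/h_n}$ for at most $0.02/a$ indices. Choose $n$ outside both exceptional sets. By \eqref{err} and Lemma~\ref{l:lip},
\[
|\eps(F_n)|\ge e^{-10.5/h_n}-Ch_n^{-2}e^{-(3\pi+3)/h_n}>e^{-11/h_n}.
\]
So $F_n$ is an $(a/2)$-seed.

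(iii) By (ii), there is an infinite sequence of successive renormalizations $F^{(j)}$, $j\ge1$, where $F^{(j)}$ is a $2^{-j}a$-seed of type \textsf{(P)}. Let $\Pi_j\subset M^2$ be the image of the rectangle $[-2\pi,2\pi]\times[-3,3]$ under the coordinate map of $F^{(j)}$. The point $\gamma(0)=(\pi,2)$ is interior to this rectangle. By the last assertion of Lemma~\ref{l:ren}, the sets $\Pi_j$ are nested and shrink to a point $z_\infty$. Each renormalization at least doubles the return times.

Fix $h_*>0$ and $L'$. For large $j$, Lemma~\ref{l:ren} applies to $F^{(j)}$ with $h_{\max}=h_*+1$. Its numbers $h_n$ form a geometric progression whose ratio tends to $1$ as $j\to\infty$. So we can choose $n=n(j)$ with $h_n\to h_*$.

Since $\lambda(F^{(j)})\to0$, estimate \eqref{close} shows that these renormalizations converge to $S_{h_*}$ on a complex domain, hence with derivatives. Their domains lie in $\Pi_j$. Letting $L'$ grow slowly with $j$ completes the proof.
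\end{proof}

\subsection{From a tangency to a seed}

Let $\{f_\mu\}$ satisfy \textsf{[A,B]}. Let $O$ be a point of the saddle orbit and $p$ its period. The map $g=f_\mu^{2p}$ has multipliers $e^{\pm\lambda}$ at $O$, with $\lambda>0$, and some reversor $R_0=Rf_\mu^j$ fixes $O$.

We linearize $R_0$ by averaging and apply Lemma~\ref{l:nf}. This gives coordinates, analytic in $\mu$, in which
\[
R_0(u,v)=(v,u),\qquad g(u,v)=(e^{\lambda_w}u,e^{-\lambda_w}v),\qquad w=uv .
\]

\begin{lm}\label{l:red}
There are arbitrarily small values of $\mu$ at which $W^u(O)$ has a generically unfolding quadratic tangency with the fixed curve of a reversor of $f_\mu$.
\end{lm}

\begin{proof}
An iterate $f_\mu^q$ takes the homoclinic point of $W^u(O)$ near a point $(0,v_0)$ with $v_0\ne0$. Let $(U(t,\mu),V(t,\mu))$ be the image of the unstable curve. We may use this $U$ in \textsf{[B]}.

Near $(0,v_0)$, the fixed curve of the reversor $R_0g^m$ is $u=ve^{-m\lambda_{uv}}$. For large $m$ it is a graph $u=\psi_m(v,\mu)=ve^{-m\lambda(\mu)}(1+o(1))$. The derivatives of $\psi_m$ up to order two are $\Oo(m^2e^{-m\lambda(\mu)})$. It suffices to find a double zero in $t$ of
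\[
\Delta_m(t,\mu)=U-\psi_m(V,\mu)
\]
at which $\partial_t^2\Delta_m\cdot\partial_\mu\Delta_m\neq0$. The required reversor is then $f_\mu^{-q}R_0g^mf_\mu^q$.

In the quadratic case, $\Delta_m\to U$ in $C^2$, and the implicit function theorem gives such zeros tending to $(0,0)$.

In the cubic case, let $s$ be the real cube root of $v_0e^{-m\lambda(0)}$, and put $t=s\tau$, $\mu=s^2\nu$. Then, in $C^2$ on compact sets,
\[
s^{-3}\Delta_m\to c_1\nu\tau+c_3\tau^3-1,\qquad c_1c_3\ne0 .
\]
The limit has a double zero at $\tau^3=-1/(2c_3)$, $\nu=-3c_3\tau^2/c_1$. Since $\tau\neq0$, this zero satisfies the required condition, and so it persists for large $m$.
\end{proof}

The next lemma is the well-known H\'enon limit of the first return maps (compare \cite{D99,DGGL}). We need it on complex domains and with an exactly linear reversor.

\begin{lm}\label{l:hen}
Suppose that, at $\mu=0$, $W^u(O)$ has a generically unfolding quadratic tangency with $\Fix R_1$, where $R_1$ is a reversor. For every $h>0$ there are $\mu_n\to0$ and renormalizations of $f_{\mu_n}$, reversed by $(x,y)\mapsto(x,-y)$, that converge to $H_h$ uniformly on compact subsets of $\mathbb C^2$.
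\end{lm}

\begin{proof}
Conjugating $R_1$ by a power of $g$, we may assume that the tangency point $z$ lies on the $u$-axis near $O$. After a change of signs, it lies on the positive half-axis.

Let $u_0=u_0(\mu)>0$ be the $u$-coordinate of the critical point of $w$ on $\Fix R_1$. Use the coordinates $(t,w)$ given by $u=u_0e^{\lambda_wt}$. After a change of parameter, $\Fix R_1$ is the curve
\[
w=\chi(t):=\mu+dt^2+\Oo(t^3),\qquad d\ne0 .
\]
Put $\omega=w-\chi(t)$. The involution $R_1$ fixes the curve $\omega=0$ pointwise, so it has the form $(t,\omega)\mapsto(t+\Oo(\omega),-\omega+\Oo(\omega^2))$.

The reversor $B_n=g^nR_0$ acts by
\[
(t,w)\mapsto(-t+T_n(w),w),\qquad T_n(w)=n+\lambda_w^{-1}\log(w/u_0^2).
\]
The function $T_n$ vanishes at a point $w_n=u_0^2e^{-n\lambda}(1+o(1))$, and near this point $T_n'=(1+o(1))/(\lambda w_n)$.

Put $A=\lambda w_n/d$. Given $M\in\mathbb R$, choose $\mu_n\to0$ solving $\mu=w_n+M\lambda w_nA$. This is possible because the right-hand side is continuous in $\mu$ and exponentially small in $n$. Define $x$ and $y$ by $t=Ax$ and $T_n(w)=Ay$. Then $\omega=\lambda w_nA\,(y-M-x^2+o(1))$, and hence
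\[
B_n(x,y)=(y-x,\,y),\qquad R_1(x,y)=(x,\,-y+2M+2x^2)+o(1)
\]
on complex compact sets.

In the coordinates $(\zeta,\zeta')=(x,y-x)$, the involution $B_n$ is the swap, and
\[
B_nR_1(\zeta,\zeta')=(2M-2\zeta+2\zeta^2-\zeta',\ \zeta)+o(1).
\]
Put $\zeta_*=1+h^2/4$ and $M=2\zeta_*-\zeta_*^2$. The substitution $\zeta=\zeta_*-h^2\xi/2$, made in both coordinates, turns the limit into \eqref{henon}.

Finally, $B_nR_1$ is an iterate of $f_{\mu_n}$. The intermediate iterates of the rescaled box make one turn along the closure of the homoclinic orbit of $z$, at distance $o(1)$ from it. The point $z$ is isolated in this closure. So $B_nR_1$ is the first return map.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t1}]
Fix $a<a_1$ and $h$ such that $H_h$ is an $a$-seed. By Lemmas~\ref{l:red} and~\ref{l:hen}, there are arbitrarily small $\mu$ for which $f_\mu$ has a renormalization as close to $H_h$ on $D_{L+1}$ as we wish. This renormalization is an $a$-seed.

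Its construction involves finitely many iterates of a complex box, and for large $n$ they stay in a compact subset of $Q$. Let $\tilde f\in\mathcal R_Q$ be close to $f_\mu$. In the same coordinates, $\tilde f$ has a nearby first return map. That map is reversed by a reversor $\widetilde B$ of $\tilde f$ which is close to $\rho$.

The change of coordinates $\frac12(\id+\rho\widetilde B)$ is close to the identity and conjugates $\widetilde B$ to $\rho$. So $\tilde f$ also has an $a$-seed as a renormalization. By Proposition~\ref{p:seed}(iii), $\tilde f$ is standard-universal. Hence $f_\mu\in\mathcal U_Q$, and the same holds for all nearby parameters.
\end{proof}

\section{Proof of Theorem~\ref{t2}}\label{s:t2}

We exhibit four nondegenerate periodic orbits of standard maps.

For $K=1$, the fixed points $(0,0)$ and $(\pi,0)$ are symmetric and have traces $3$ and $1$. So the first is a saddle and the second is elliptic.

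For $K>2\pi$, choose $x_0$ with $K\sin x_0=2\pi$. The sequence $x_0,\ x_0+\pi,\ x_0,\ x_0+\pi,\dots$ solves \eqref{std}. It gives an orbit of period two on the cylinder, with trace
\[
(2+K\cos x_0)(2-K\cos x_0)-2=2+4\pi^2-K^2 .
\]
The set $\{x_0,x_0+\pi\}$ is invariant under $x\mapsto-x$ only if $\sin x_0\cos x_0=0$. So this orbit is asymmetric. For $K^2=4\pi^2+2$ its multipliers are $\pm i$. For $K^2=4\pi^2+8$ its trace is $-6$, and it is a saddle.

These orbits persist in every reversible map that is $C^1$-close to the corresponding standard map on a suitable compact set. The two fixed points remain symmetric by local uniqueness. Their Jacobians satisfy $J^2=1$ and are close to $1$, so $J=1$. The orbits of period two remain asymmetric, and their Jacobians are close to $1$.

If $f$ is standard-universal, each of the four orbits thus yields a sequence of periodic orbits of $f$ of the same kind. Their periods tend to infinity, and they accumulate at $z_\infty$. This proves the first assertion.

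Suppose now that only finitely many nondegenerate asymmetric orbits have $J=1$. An orbit with non-real multipliers has both multipliers of modulus $\sqrt J$. If $J\neq1$, this orbit and its image under $R$ are a sink and a source, in some order. Likewise, an asymmetric saddle with $J\ne1$ and its image have Jacobians on opposite sides of $1$.

The renormalization domains are symmetric, so both orbits of each couple pass through them. All the required families are therefore infinite and accumulate at $z_\infty$. \qed

\section{Proof of Theorems~\ref{t3} and~\ref{t4}}\label{s:t34}

\subsection{Proof of Theorem~\ref{t3}}

Suppose that $f^Y$ has nondegenerate asymmetric periodic orbits $\Gamma_1,\dots,\Gamma_m$ belonging to distinct couples. They depend smoothly on $Y$. We claim that the differentials of $\log|J(\Gamma_i)|$ with respect to $Y$ are linearly independent.

Let $Z$ be a polynomial map vanishing on $A_Y^{-1}(\bigcup_i\Gamma_i\cup R\Gamma_i)$, and put $K_s=A_{Y+sZ}A_Y^{-1}$. Then $f^{Y+sZ}=K_sf^YRK_s^{-1}R$, and $K_s$ fixes every point of the $2m$ orbits. So the orbits do not move, and $\log|J(\Gamma_i)|$ changes by
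\[
\sum_{z\in\Gamma_i}\log|\det DK_s(z)|-\sum_{z\in R\Gamma_i}\log|\det DK_s(z)| .
\]
By polynomial interpolation, we can prescribe $DZ$ at the finitely many points involved. Since $D\,\mathrm{pr}$ is onto, we can make $\frac{d}{ds}DK_s|_{s=0}$ equal to the identity at one point of $\Gamma_i$ and to zero at all the other points. This changes $\log|J(\Gamma_i)|$ to first order and does not change the other Jacobians. The claim follows.

Thus the equations $J(\Gamma_1)=\dots=J(\Gamma_m)=1$ locally define a submanifold of codimension $m$. The space $\mathcal B$ is separable, so countably many such local pieces cover all choices of $Y$, periods and orbits. Together with Theorem~\ref{t2}, this proves (a).

For (b), let $\mu$ have $k$ components, and take $m=k+1$. Near a solution $(\mu,Y)$ of these equations, split $\mathcal B=\mathcal E\oplus\mathcal E'$, where $\mathcal E$ is spanned by the $m$ directions just constructed. The solutions form a smooth graph $Y_{\mathcal E}=\Psi(\mu,Y_{\mathcal E'})$.

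Restrict $\mu$ to a compact cube and $Y_{\mathcal E'}$ to a closed ball. The projection of this piece of the graph to $\mathcal B$ is closed. It meets each translate of $\mathcal E$ in a Lipschitz image of a $k$-dimensional cube, which has zero $(k+1)$-dimensional measure. So the projection is nowhere dense and shy.

Countably many such projections suffice, and a countable union of shy sets is shy \cite{HSY}. For $Y$ outside their union, no map $f_\mu^Y$ has more than $k$ couples of nondegenerate asymmetric orbits with $J=1$. Theorem~\ref{t2} now gives (b). \qed

\subsection{Proof of Theorem~\ref{t4}}

Choose $Q$ so small that $f_\mu^Y\in\mathcal R_Q$ depends continuously on $(\mu,Y)$ near $(0,0)$. By Theorem~\ref{t1}, every segment $[-\mu_0,\mu_0]$ contains a compact interval $\delta$ on which $f_\mu\in\mathcal U_Q$. Since $\mathcal U_Q$ is open, $f^Y_\mu\in\mathcal U_Q$ for all $\mu\in\delta$ and all small $Y$. Theorem~\ref{t3}(b) gives (a).

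For (b), take $Y$ typical in the sense of Theorem~\ref{t3}(b). Apply Theorem~\ref{t1} to $\{f_\mu^Y\}$ at each parameter where \textsf{[A,B]} hold. These parameters are dense in a Newhouse interval. So the standard-universal maps fill an open and dense subset of that interval, and all of them have reversible mixed dynamics. \qed

\section{Some examples}\label{s:ex}

\subsection{Reversible perturbations of the standard map}

In the coordinates $(x,hy)$, the map $S_h$ is an analytic diffeomorphism of the torus, reversed by $x\mapsto-x$. By Proposition~\ref{p:seed}(i), it is itself a seed for an open set of values of $h$ accumulating at $0$. For these values $S_h\in\mathcal U_Q$, provided that $Q$ contains the closure of $D_L$.

Now let $\{f_\mu\}$ be any analytic family, with any finite number of parameters, that stays close to such an $S_h$ in $\mathcal R_Q$. All its members are standard-universal. By Theorem~\ref{t3}(b), after a typical perturbation that is small in $\mathcal R_Q$, the family has infinitely many sinks, sources and elliptic orbits for \emph{all} parameter values. This example uses only the first limit in \eqref{gelf}.

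Reversible maps have infinite codimension among all diffeomorphisms, so this does not contradict the conjecture of \cite{P00}. It shows that the analogue of that conjecture for analytic reversible surface maps is false.

\subsection{The conservative H\'enon map}

In the same way, $H_h$ is a seed for an open set of values of $h$ accumulating at the saddle-centre bifurcation $h=0$. At each of these values, the H\'enon map and all its small analytic reversible perturbations are standard-universal. By Theorem~\ref{t2}, they have infinitely many asymmetric periodic orbits with non-real multipliers. For $H_h$ itself these orbits are elliptic. For non-conservative perturbations, such as those constructed in \cite{GGS}, each of these orbits whose Jacobian differs from $1$ is a sink or a source.

\end{document}
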